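\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\hw}{\widehat{\omega}}
\newcommand{\e}{\epsilon}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{The Calabi conjecture on measured K\"ahler laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Calabi conjecture along the leaves of a compact K\"ahler
lamination with an ergodic invariant transverse measure. Nothing is
assumed about the growth or the curvature of the leaves. The metric
with prescribed volume form is unique in its reduced cohomology class
and is smooth on almost every leaf, although in general it is
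unbounded on the lamination. When the leafwise first Chern class
vanishes, we obtain Ricci-flat metrics and a Bochner principle.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a compact metrizable space, laminated by complex manifolds
of dimension $n$. Forms and differential operators on $X$ are always
taken along the leaves, and $C^\infty(X)$ denotes the space of
functions whose leafwise derivatives of all orders exist and are
continuous on $X$. Fix a K\"ahler form $\omega$ with coefficients of
this regularity.

We suppose that $X$ carries an ergodic invariant transverse measure.
Forms of top degree can then be integrated over $X$, and we scale the
measure so that $\omega^n$ defines a probability measure $m$. Given
$F\in C^\infty(X)$ with
\begin{equation}\label{eq:norm}
 \int_X e^F\omega^n = \int_X\omega^n = 1,
\end{equation}
the Calabi problem asks for a K\"ahler form $\hw$ in the class of
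$\omega$ such that
\begin{equation}\label{eq:MA}
 \hw^n = e^F\omega^n.
\end{equation}

If $X$ consists of a single compact leaf, this was solved by
Yau~\cite{Yau}, with $\hw=\omega+\ddbar u$. When the leaves are not
compact, one cannot expect a potential $u$. Already for $n=1$ it would
solve $\Delta u=e^F-1$, and on a linear foliation of a torus with
Liouville slopes, small divisors can rule out even an integrable
solution. The class must therefore be understood in the sense of
reduced cohomology.

\begin{defn}\label{defn:class}
A real $(1,1)$-form $S$ with integrable coefficients belongs to
$[\omega]$ if there are $u_k\in C^\infty(X)$ such that
$\omega+\ddbar u_k\to S$ in $L^1(X,m)$.
\end{defn}

With this definition Yau's theorem extends to all measured
laminations.

\begin{thm}\label{thm:main}
Let $F\in C^\infty(X)$ satisfy \eqref{eq:norm}. There is a form
$\hw\in[\omega]$ whose restriction to almost every leaf is a smooth
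K\"ahler metric satisfying \eqref{eq:MA}. It is unique up to sets of
measure zero, and the map $F\mapsto\hw$ is continuous from $C^0$ to
$L^1$.
\end{thm}

The theorem applies, for instance, to a non-singular holomorphic
foliation of a compact K\"ahler manifold with an ergodic invariant
transverse measure. Another class of examples comes from a Galois
covering $\widetilde M\to M$ of a compact K\"ahler manifold, with an
arbitrary group $\Gamma$. Let $Y\subset C^\infty(\widetilde M)$ be a
compact invariant set with an ergodic invariant probability measure,
and take $X=(\widetilde M\times Y)/\Gamma$. We then find that the
random volume form $e^f\omega^n$, $f\in Y$, normalized by a constant,
is the volume form of an equivariant random K\"ahler metric on
$\widetilde M$.

For laminations by Riemann surfaces, canonical metrics were studied by
Candel~\cite{Candel} and Ghys~\cite{Ghys}. In higher dimensions El
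Kacimi-Alaoui~\cite{EK} proved the Calabi conjecture in the
\emph{transverse} direction for homologically orientable transversely
K\"ahler foliations, where the relevant operators are Fredholm. On a
single non-compact manifold, Cheng--Yau~\cite{CY} solved the equation
with an additional factor $e^{\e u}$, $\e>0$, under an assumption of
bounded geometry. The theory without this factor, which goes back to
Tian--Yau~\cite{TY}, relies on decay of $F$ at infinity, whereas our
data are recurrent along the leaves. We do not know of a previous
existence theorem for \eqref{eq:MA} on laminations with non-compact
leaves of dimension $n\geq2$.

There are two obstacles. The first is that the complex
Monge--Amp\`ere equation has no purely local regularity theory (see
B\l ocki~\cite{Bl}). The second is that the usual global estimates are
false in this setting, as the next result shows. It also shows that
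the solution in Theorem~\ref{thm:main} cannot be taken to be
continuous on $X$.

\begin{prop}\label{prop:example}
For each $n\geq2$ there is a lamination as above, with flat leaves
$\mathbf{C}^n$, such that $\tr_\omega\hw\notin L^\infty(X,m)$ for a
residual set of $F\in C^\infty(X)$ satisfying \eqref{eq:norm}.
\end{prop}

We start from the Cheng--Yau metrics
$\omega_\e=\omega+\ddbar u_\e$, with volume forms
$e^{F+\e u_\e}\omega^n$. This approximation is standard in stochastic
homogenization, see Caffarelli--Souganidis--Wang~\cite{CSW}. The
potentials $u_\e$ need not converge, but the arithmetic--geometric
mean inequality shows that the forms $\omega_\e$ converge in measure
to some $\hw$. The main task is to prove that $\hw$ is smooth.

For this we replace the subsolution $0$ in Yau's second order estimate
by subsolutions that follow $u_\e$, obtained from a second
Monge--Amp\`ere equation. In the limit the subsolutions become
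singular, and the estimate only gives smoothness of $\hw$ where their
Lelong numbers are small. Up to this point the situation resembles
that of a big class on a compact manifold, as in Tsuji~\cite{Tsuji}
and Boucksom--Eyssidieux--Guedj--Zeriahi~\cite{BEGZ}. To remove the
singular set we use ergodicity to make the subsolutions approximate
the form $\frac12(\hw+\omega)$. By construction they are at least as
singular as $\hw$. So each Lelong number of $\hw$ is at most half of
itself and must vanish, and then the Lelong numbers of the
subsolutions tend to zero.

As in the compact case, Theorem~\ref{thm:main} allows us to prescribe
the Ricci form. In particular we have the following.

\begin{cor}\label{cor:RF}
Suppose that $\Ric(\omega)=\ddbar F$ for some $F\in C^\infty(X)$. Then
$[\omega]$ contains a form $\hw$ which is a smooth Ricci-flat K\"ahler
metric on almost every leaf. Every continuous, leafwise holomorphic
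tensor field on $X$ is $\hw$-parallel on almost every leaf.
\end{cor}

We do not prove that these Ricci-flat metrics are complete. It would
be interesting to know whether they are, since this would be the first
step towards a Beauville--Bogomolov decomposition of the leaves.

Section~\ref{sec:pert} introduces the metrics $\omega_\e$, and
Section~\ref{sec:stab} proves their convergence in measure. The
subsolutions and the second order estimate are in
Section~\ref{sec:sub}. We obtain regularity outside an analytic set in
Section~\ref{sec:local}, and finish the proof of
Theorem~\ref{thm:main} in Section~\ref{sec:lelong}.
Corollary~\ref{cor:RF} is proved in Section~\ref{sec:RF}, and
Proposition~\ref{prop:example} in Section~\ref{sec:ex}.

\section{The perturbed equation}\label{sec:pert}
We refer to Candel--Conlon~\cite{CC} for background on laminations.
Let $B_r\subset\mathbf{C}^n$ be the ball of radius $r$ about the
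origin. We fix finitely many flow boxes $B_3\times Z$, each relatively
compact in a larger flow box, such that the sets $B_1\times Z$ cover
$X$. The transverse measure gives a finite measure $\mu$ on each $Z$,
and on $B_3\times Z$ the measure $m$ is comparable to the product of
Lebesgue measure with $\mu$. A leaf meets each transversal in a
countable set, so by invariance a null set of plaques is contained in
a null set of leaves.

We call an integrable form closed if it is closed, as a current, on
almost every plaque. A partition of unity gives Stokes' formula
$\int_X d\beta=0$ whenever the $(2n-1)$-form $\beta$ and its leafwise
differential are integrable. In particular, if $S$ is a closed
integrable $(1,1)$-form, $u\in C^\infty(X)$ and $c\in\mathbf{R}$, then
\begin{equation}\label{eq:stokes}
 \int_X S\wedge(\omega+\ddbar u)^{n-1}=\int_X S\wedge\omega^{n-1},
 \qquad \int_X(c\omega+\ddbar u)^n=c^n.
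\end{equation}
Every $S\in[\omega]$ is closed and has $\int_X S\wedge\omega^{n-1}=1$.

Ergodicity will be used only through the following lemma.

\begin{lem}\label{lem:erg}
Suppose that $f_k\in C^\infty(X)$ are uniformly bounded and
$\int_X|\nabla f_k|_\omega\,dm\to0$. Then a subsequence converges to a
constant in the weak-$*$ topology of $L^\infty(X,m)$.
\end{lem}
\begin{proof}
Let $f$ be a weak-$*$ limit. Integrating by parts in a flow box, we
see that the leafwise derivatives of $f$ vanish on almost every
plaque. So $f$ agrees almost everywhere with a function that is
constant on leaves, and it is constant by ergodicity.
\end{proof}

\begin{prop}\label{prop:CY}
Let $c,\lambda>0$ and $G\in C^\infty(X)$. There is a unique
$u\in C^\infty(X)$ such that $c\omega+\ddbar u>0$ and
\[ (c\omega+\ddbar u)^n=e^{\lambda u+G}\omega^n. \]
\end{prop}
\begin{proof}
The leaves and their universal covers are complete and have bounded
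geometry of every order, with uniform bounds. On such a manifold
Cheng--Yau~\cite[Section 4]{CY} show that there is a unique bounded
solution for which $c\omega+\ddbar u$ is uniformly equivalent to
$\omega$. The equivalence constant and the $C^k$-norms of $u$ are
bounded in terms of $c$, $\lambda$ and the bounds for $G$ and the
geometry. Solving on each leaf defines $u$ on $X$.

To check continuity, let $x_i\to x$, and let $\widetilde L$ be the
universal cover of the leaf through $x$. Larger and larger compact
subsets of $\widetilde L$ lift, by local diffeomorphisms, to the
leaves through the $x_i$, in such a way that the pulled back complex
structures, metrics and functions $G$ converge smoothly to those of
$\widetilde L$. Any subsequential limit of the pullbacks of $u$ is a
solution on $\widetilde L$ with the same bounds. By uniqueness it is
the lift of $u$. So $u$ and its leafwise derivatives are continuous at
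$x$.
\end{proof}

From now on $F$ satisfies \eqref{eq:norm}. For $\e\in(0,1]$ we define
$u_\e\in C^\infty(X)$ and the K\"ahler form $\omega_\e$ by
\begin{equation}\label{eq:eps}
 \omega_\e=\omega+\ddbar u_\e,\qquad
 \omega_\e^n=e^{F+v_\e}\omega^n,\qquad v_\e=\e u_\e.
\end{equation}
Evaluating at the extrema of $u_\e$ on $X$ gives
$|v_\e|\leq\sup|F|$. Hence the probability measures $\omega_\e^n$ are
comparable to $m$, uniformly in $\e$.

\begin{prop}\label{prop:v}
As $\e\to0$ we have $v_\e\to0$ in $L^2(X,m)$.
\end{prop}
\begin{proof}
By Stokes' formula and \eqref{eq:stokes},
\[ \int_X\sqrt{-1}\partial u_\e\wedge\overline\partial u_\e\wedge\omega^{n-1}
 =\int_X u_\e(\omega-\omega_\e)\wedge\omega^{n-1}\leq2\sup|u_\e|. \]
Multiplying by $\e^2$ we get $\int_X|\nabla v_\e|^2\,dm\leq C\e$.
Since $1-e^F$ has mean zero, Lemma~\ref{lem:erg} implies
\begin{equation}\label{eq:v1}
 \int_X v_\e(1-e^F)\,\omega^n\to0.
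\end{equation}
Another integration by parts gives
\[ \int_X u_\e(\omega_\e^n-\omega^n)
 =-\sum_{j=0}^{n-1}\int_X\sqrt{-1}\partial u_\e\wedge\overline\partial u_\e
 \wedge\omega_\e^j\wedge\omega^{n-1-j}\leq0. \]
Therefore
\[ \int_X v_\e(e^{v_\e}-1)e^F\omega^n
 =\int_X v_\e(\omega_\e^n-e^F\omega^n)
 \leq\int_X v_\e(1-e^F)\,\omega^n. \]
As $v_\e$ is uniformly bounded, the left hand side is at least
$C^{-1}\|v_\e\|_{L^2}^2$, and the result follows from \eqref{eq:v1}.
\end{proof}

\section{Stability}\label{sec:stab}
Two cohomologous K\"ahler forms on a compact manifold with the same
volume form give equality in the arithmetic--geometric mean
inequality, and so they coincide. See Fu--Xiao~\cite{FX} for an
argument of this kind. It makes no reference to potentials, and we use
an approximate version of it.

Let us say that a sequence of closed, integrable, non-negative
$(1,1)$-forms $S_k$ is an \emph{approximating sequence} if
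\[ \int_X S_k\wedge\omega^{n-1}=1,\qquad
 \frac{S_k^n}{\omega^n}\to e^F\ \text{ in measure}. \]
Here $S_k^n$ is the pointwise power. By Proposition~\ref{prop:v}, the
forms $\omega_{\e_k}$ give such a sequence whenever $\e_k\to0$.

\begin{lem}\label{lem:amgm}
If $S_k$ is an approximating sequence and $\e_k\to0$, then the
eigenvalues of $S_k$ with respect to $\omega_{\e_k}$ converge to $1$
in measure.
\end{lem}
\begin{proof}
Let $a_k\geq g_k\geq0$ be the arithmetic and geometric means of these
eigenvalues. By Proposition~\ref{prop:v} we have $g_k\to1$ in measure,
so the negative part of $a_k-1$, which is bounded by $1$, tends to
zero in $L^1$. From \eqref{eq:stokes},
\[ \int_X(a_k-1)\,\omega_{\e_k}^n
 =\int_X S_k\wedge\omega_{\e_k}^{n-1}-1=0, \]
and so $a_k\to1$ in $L^1$. An $n$-tuple of non-negative numbers whose
two means are both close to $1$ is close to $(1,\ldots,1)$.
\end{proof}

\begin{prop}\label{prop:stab}
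There is an integrable $(1,1)$-form $\hw$, positive definite and
satisfying \eqref{eq:MA} almost everywhere, to which every
approximating sequence converges in measure. If $\hw$ is closed, then
the convergence also holds in $L^1$.
\end{prop}
\begin{proof}
For positive definite Hermitian forms $P,Q$ let
$d(P,Q)=\max_i|\log\lambda_i|$, where the $\lambda_i$ are the
eigenvalues of $Q^{-1}P$. This is a complete metric. Applying
Lemma~\ref{lem:amgm} to $S_k=\omega_{\delta_k}$ for arbitrary
sequences $\delta_k,\e_k\to0$, we see that $\omega_\e$ is Cauchy in
measure with respect to $d$. Let $\hw$ be its limit. It satisfies
\eqref{eq:MA} by Proposition~\ref{prop:v}, and
$\int_X\hw\wedge\omega^{n-1}\leq1$ by Fatou's lemma.
Lemma~\ref{lem:amgm} shows that every approximating sequence has the
same limit.

If $\hw$ is closed, then \eqref{eq:stokes} and the
arithmetic--geometric mean inequality give
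\[ \int_X\hw\wedge\omega^{n-1}=\int_X\hw\wedge\omega_\e^{n-1}
 \geq\int_X e^{-v_\e/n}\omega_\e^n\to1. \]
So for an approximating sequence the non-negative functions
$\tr_\omega S_k$ have the same integral as their limit in measure.
They therefore converge in $L^1$. Since $|S_k|\leq C\tr_\omega S_k$,
the $S_k$ are uniformly integrable, and they converge in $L^1$ too.
\end{proof}

A limit in measure of closed forms need not be closed. We will show in
Proposition~\ref{prop:closed} that $\hw$ is.

\section{Subsolutions}\label{sec:sub}
Yau's second order estimate bounds $\omega_\e$ in terms of
$u_\e-\inf u_\e$, which we cannot control. As in Guan~\cite{Guan} and
Sz\'ekelyhidi~\cite{Sz}, one can measure $u_\e$ against any function
$\underline u$ for which $\omega+\ddbar\underline u$ has a positive
lower bound. We want such a function to lie below $u_\e$ everywhere,
and within a bounded distance of it on most of $X$. We construct it
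using the equation by which Berman~\cite{Ber} approximates
plurisubharmonic envelopes.

Let $\eta\in(0,1)$ and $\lambda>0$. By Proposition~\ref{prop:CY} there
is a function $\underline u\in C^\infty(X)$ such that
\begin{equation}\label{eq:sub}
 R=(1-\eta)\omega+\ddbar\underline u>0,\qquad
 R^n=e^{\lambda(\underline u-u_\e)}\omega_\e^n.
\end{equation}
We write
\begin{equation}\label{eq:theta}
 \psi=\underline u-u_\e,\qquad
 \theta=\omega_\e+\ddbar\psi=R+\eta\omega.
\end{equation}
All of these depend on $\e,\eta,\lambda$. From \eqref{eq:stokes} we
have
\begin{equation}\label{eq:mass}
 \int_X e^{\lambda\psi}\omega_\e^n=(1-\eta)^n.
\end{equation}

\begin{prop}\label{prop:C2}
We have $\psi\leq0$, and
\begin{equation}\label{eq:C2}
 \tr_\omega\omega_\e\leq Ce^{-A\psi}\quad\text{on }X,
\end{equation}
where $A,C>0$ depend on $\omega$, $F$ and $\eta$, but not on $\e$ or
$\lambda$.
\end{prop}
\begin{proof}
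At a maximum of $\psi$ we have $0<R\leq\omega_\e-\eta\omega$. Hence
$e^{\lambda\psi}\leq1$ there, and $\psi\leq0$ everywhere.

Let $\Delta_\e=\tr_{\omega_\e}\ddbar$, and let $-b\leq0$ be a lower
bound for the bisectional curvature of $\omega$. The inequality of
Aubin~\cite{Aubin} and Yau~\cite{Yau} states that
\[ \Delta_\e\log\tr_\omega\omega_\e\geq
 -\frac{\tr_\omega\Ric(\omega_\e)}{\tr_\omega\omega_\e}
 -b\tr_{\omega_\e}\omega. \]
From \eqref{eq:eps} we get
\begin{equation}\label{eq:ric}
 \Ric(\omega_\e)=\Ric(\omega)-\ddbar F+\e\omega-\e\omega_\e,
\end{equation}
so $\tr_\omega\Ric(\omega_\e)$ is bounded above. In addition
$\tr_\omega\omega_\e$ has a positive lower bound, because
$\omega_\e^n/\omega^n$ does. Since $\theta\geq\eta\omega$, we also have
\[ \Delta_\e\psi=\tr_{\omega_\e}\theta-n\geq\eta\tr_{\omega_\e}\omega-n. \]
With $A=(b+1)/\eta$ it follows that
\[ \Delta_\e(\log\tr_\omega\omega_\e+A\psi)\geq\tr_{\omega_\e}\omega-C. \]
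At a maximum of $\log\tr_\omega\omega_\e+A\psi$ on $X$ we thus have
$\tr_{\omega_\e}\omega\leq C$, and so
\[ \tr_\omega\omega_\e\leq
 n\frac{\omega_\e^n}{\omega^n}(\tr_{\omega_\e}\omega)^{n-1}\leq C'. \]
As $\psi\leq0$, the maximum is at most $\log C'$. This is
\eqref{eq:C2}.
\end{proof}

\section{Regularity outside an analytic set}\label{sec:local}
For a closed positive $(1,1)$-current $S$, locally equal to
$\ddbar g$, we write
\[ \nu(S,x)=\liminf_{z\to x}\frac{g(z)}{\log|z-x|} \]
for the Lelong number. It is finite, and at a fixed point $x$ it is
upper semicontinuous under weak convergence of $S$. We will use the
following results.

\begin{itemize}
\item[(a)] For $c>0$, the set $\{x:\nu(S,x)\geq c\}$ is a proper
 analytic subset (Siu~\cite{Siu}).
\item[(b)] Suppose that $g_k\to g$ in $L^1_{loc}$, where the functions
 are plurisubharmonic, and that $q\,\nu(\ddbar g,x)<2$ with $q>0$.
 Then the integrals of $e^{-qg_k}$ over some neighborhood of $x$ are
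 bounded for large $k$ (Skoda~\cite{Skoda},
 Demailly--Koll\'ar~\cite{DK}).
\item[(c)] Suppose that $\varphi\in W^{2,p}_{loc}$ is plurisubharmonic,
 where $p>n(n-1)$, and that $\det(\varphi_{i\bar j})$ equals a smooth
 positive function almost everywhere. Then $\Delta\varphi$ is locally
 bounded (B\l ocki--Dinew~\cite{BD}). It follows that $\varphi$ is
 $C^{2,\alpha}$ (Wang~\cite{Wang}), and hence smooth.
\item[(d)] If a closed positive current on the complement of a proper
 analytic subset has locally finite mass near that subset, then its
 extension by zero is closed (Skoda--El Mir, see
 \cite[Chapter III]{Dem}).
\end{itemize}

We fix $p=n^2+1$.

\begin{prop}\label{prop:local}
Let $\alpha_k$ be smooth K\"ahler forms on a plaque $B_3$, with
uniformly bounded mass, which converge almost everywhere to a form
$\alpha$ with $\alpha^n=e^F\omega^n$. Suppose that there are smooth
functions $\psi_k\leq0$ and constants $A,C,N>0$ such that
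\begin{itemize}
\item[(i)] $\theta_k=\alpha_k+\ddbar\psi_k\geq0$,
\item[(ii)] $\tr_\omega\alpha_k\leq Ce^{-A\psi_k}$,
\item[(iii)] $\psi_k\geq-N$ on a subset of $B_1$ with at least half of
 its Lebesgue measure.
\end{itemize}
Then along a subsequence $\alpha_k$ and $\theta_k$ converge weakly on
$B_2$ to closed positive currents $\alpha_\infty$ and $\theta_\infty$,
with
\begin{equation}\label{eq:lelong}
 \nu(\alpha_\infty,x)\leq\nu(\theta_\infty,x)\quad\text{for all }x\in B_2.
\end{equation}
Moreover, outside the proper analytic subset
\[ E=\{x\in B_2:\nu(\theta_\infty,x)\geq(pA)^{-1}\}, \]
the form $\alpha$ agrees almost everywhere with a smooth K\"ahler
form.
\end{prop}
\begin{proof}
By the mass bound and the local $\partial\overline\partial$-lemma, we
can write $\alpha_k=\ddbar\varphi_k$ on $B_2$, where the
$\varphi_k\leq0$ are bounded in $L^1(B_2)$. The functions
$g_k=\varphi_k+\psi_k$ are non-positive, and they are plurisubharmonic
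by (i). By (iii) no subsequence of them tends to $-\infty$ uniformly
on $B_1$. After passing to a subsequence we therefore have
$\varphi_k\to\varphi$ and $g_k\to g$ in $L^1_{loc}(B_2)$, for
plurisubharmonic functions $g\leq\varphi$. Setting
$\alpha_\infty=\ddbar\varphi$ and $\theta_\infty=\ddbar g$, we obtain
\eqref{eq:lelong}. The set $E$ is analytic by (a).

Let $x\in B_2\setminus E$. Since $\psi_k\geq g_k$, condition (ii)
gives
\[ (\tr_\omega\alpha_k)^p\leq C^pe^{-pAg_k}. \]
By (b) the forms $\alpha_k$ are bounded in $L^p$ near $x$, so they
converge to $\alpha$ in $L^1$ there. Thus near $x$ we have
$\ddbar\varphi=\alpha\in L^p$. In particular $\Delta\varphi\in L^p$,
and so $\varphi\in W^{2,p}_{loc}$. By (c), $\varphi$ is smooth near
$x$.
\end{proof}

To verify the hypotheses on most plaques, we let the subsequence
depend on the plaque. We use the following form of Fatou's lemma.
\begin{itemize}
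\item[($*$)] If $Y_k\subset Z$ satisfy $\mu(Y_k)\leq\delta$ for all
 large $k$, then for every $t\in Z$ outside a set of measure at most
 $\delta$ there are infinitely many $k$ with $t\notin Y_k$.
\end{itemize}

\begin{prop}\label{prop:closed}
The form $\hw$ is closed. Consequently every approximating sequence
converges to $\hw$ in $L^1$, and $\hw\in[\omega]$.
\end{prop}
\begin{proof}
Choose $\e_k\to0$ such that $\omega_{\e_k}\to\hw$ almost everywhere.
Fix $\eta\in(0,1)$, and let $\psi_k$ be the function in
\eqref{eq:theta} for the parameters $\e_k$, $\eta$ and $\lambda=1$.
From \eqref{eq:mass},
\[ \int_X(1-e^{\psi_k})\,\omega_{\e_k}^n\leq n\eta. \]
The integrand is non-negative, so $m(\{\psi_k<-1\})\leq C\eta$, with
$C$ independent of $k$ and $\eta$.

In a flow box $B_3\times Z$, let $Y_k$ consist of those $t$ for which
either $\omega_{\e_k}$ has mass greater than $\eta^{-1}$ on
$B_3\times\{t\}$, or $\psi_k<-1$ on more than half of
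$B_1\times\{t\}$. Chebyshev's inequality gives $\mu(Y_k)\leq C\eta$.
By ($*$) and Proposition~\ref{prop:C2}, for all $t$ outside a set of
measure $C\eta$ we can apply Proposition~\ref{prop:local} to a
subsequence of the $\omega_{\e_k}$ on $B_3\times\{t\}$.

Letting $\eta\to0$, we find that on almost every plaque
$B_2\times\{t\}$ the integrable form $\hw$ is closed outside a proper
analytic subset. By (d) it is closed on the whole plaque. The
remaining claims follow from Proposition~\ref{prop:stab}.
\end{proof}

\section{Vanishing of the Lelong numbers}\label{sec:lelong}
We now fix $\eta=\frac12$, so that the constant $A$ in \eqref{eq:C2}
is fixed as well, and we let $\lambda\to0$. It is important that no
relation between $\e$ and $\lambda$ is required in the next result.

\begin{prop}\label{prop:half}
Let $\eta=\frac12$. As $(\e,\lambda)\to(0,0)$, we have
$\lambda\psi\to-n\log2$ in measure, and
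$\theta\to\frac12(\hw+\omega)$ in $L^1$.
\end{prop}
\begin{proof}
We work along an arbitrary sequence of parameters tending to $(0,0)$,
and write $w=\lambda\psi\leq0$. Fix numbers $-n\log2<a<a'$, and a
smooth non-decreasing function $\chi:\mathbf{R}\to[0,1]$ which
vanishes on $(-\infty,a]$ and equals $1$ on $[a',\infty)$. Recall that
$R=\omega_\e-\frac12\omega+\ddbar\psi$. For any K\"ahler form $\beta$
with coefficients in $C^\infty(X)$, Stokes' formula gives
\begin{equation}\label{eq:parts}
\begin{aligned}
 \int_X\chi(w)&\Big(\omega_\e-\frac12\omega-R\Big)\wedge\beta^{n-1}\\
 &=\lambda\int_X\chi'(w)\sqrt{-1}\partial\psi\wedge\overline\partial\psi
 \wedge\beta^{n-1}\geq0.
\end{aligned}
\end{equation}

First take $\beta=\omega$. The left hand side is then at most
$\int_X\omega_\e\wedge\omega^{n-1}=1$, and so
\[ \int_X|\nabla\chi(w)|^2\,dm
 =\lambda^2\int_X\chi'(w)^2|\nabla\psi|^2\,dm\leq C\lambda. \]
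By Lemma~\ref{lem:erg}, along a subsequence $\chi(w)$ converges
weak-$*$ to a constant $\kappa\geq0$.

Next take $\beta=\omega_\delta$ for a fixed $\delta>0$. Since
$\omega_\e\to\hw$ in $L^1$, equations \eqref{eq:parts} and
\eqref{eq:stokes} imply
\begin{equation}\label{eq:upper}
 \limsup\int_X\chi(w)\,R\wedge\omega_\delta^{n-1}
 \leq\kappa\int_X\Big(\hw-\frac12\omega\Big)\wedge\omega_\delta^{n-1}
 =\frac\kappa2.
\end{equation}
On the other hand $R^n=e^{w+v_\e+F}\omega^n$, and $w\geq a$ wherever
$\chi(w)\neq0$. The arithmetic--geometric mean inequality gives
\[ \int_X\chi(w)\,R\wedge\omega_\delta^{n-1}
 \geq e^{a/n}\int_X\chi(w)\,e^{v_\e/n}e^{(n-1)v_\delta/n}e^F\omega^n. \]
We pass to the limit along the subsequence, and then let $\delta\to0$,
using Proposition~\ref{prop:v} both times. Comparing with
\eqref{eq:upper}, we obtain $e^{a/n}\kappa\leq\kappa/2$. As
$e^{a/n}>\frac12$, this forces $\kappa=0$.

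The same argument applies to every subsequence, so
$m(\{w\geq a'\})\to0$ for every $a'>-n\log2$. Thus the positive part
of the bounded function $e^w-2^{-n}$ tends to zero in $L^1$. By
\eqref{eq:mass} this function has mean zero with respect to
$\omega_\e^n$. Hence $e^w\to2^{-n}$ in $L^1$, which proves the first
claim.

It follows that $(2R)^n/\omega^n\to e^F$ in measure, so the forms $2R$
are an approximating sequence. By Proposition~\ref{prop:closed} they
converge to $\hw$ in $L^1$. The second claim follows, since
$\theta=R+\frac12\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We already know that $\hw\in[\omega]$, and that \eqref{eq:MA} holds
almost everywhere. To prove smoothness, fix a flow box $B_3\times Z$.
Choose $\e_k\to0$ such that on almost every plaque
$\omega_{\e_k}\to\hw$ both almost everywhere and in $L^1$.

By Proposition~\ref{prop:half}, for each $j\geq1$ there is a
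$\lambda_j>0$ with the following property. If $\psi_{j,k}$ and
$\theta_{j,k}$ correspond to the parameters $\e_k$, $\eta=\frac12$ and
$\lambda_j$, then for all sufficiently large $k$
\[ \int_X\Big|\theta_{j,k}-\frac12(\hw+\omega)\Big|\,dm\leq4^{-j},
 \qquad m(\{\psi_{j,k}<-n/\lambda_j\})\leq2^{-j}. \]
Let $Y_{j,k}$ be the set of $t\in Z$ for which either
\[ \int_{B_3\times\{t\}}\Big|\theta_{j,k}-\frac12(\hw+\omega)\Big|\,\omega^n>2^{-j}, \]
or $\psi_{j,k}<-n/\lambda_j$ on more than half of $B_1\times\{t\}$.
Then $\mu(Y_{j,k})\leq C2^{-j}$ for large $k$. By ($*$) and the
Borel--Cantelli lemma, almost every $t$ has the following property:
for all sufficiently large $j$, there are infinitely many $k$ with
$t\notin Y_{j,k}$.

Fix such a $t$, and work on its plaque. For each large $j$ we apply
Proposition~\ref{prop:local} along these values of $k$, with
$N=n/\lambda_j$. By Proposition~\ref{prop:C2} the constant $A$ does
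not depend on $j$, and by our choice of the $\e_k$ the limit current
$\alpha_\infty$ is $\hw$. We obtain closed positive currents
$\Theta_j$ on $B_2$, weak limits of the $\theta_{j,k}$, such that
\begin{equation}\label{eq:final1}
 \nu(\hw,x)\leq\nu(\Theta_j,x)\quad\text{for all }x\in B_2,
\end{equation}
and such that $\hw$ is a smooth K\"ahler form near every $x$ with
$\nu(\Theta_j,x)<(pA)^{-1}$.

The mass of $\Theta_j-\frac12(\hw+\omega)$ on $B_2$ is at most
$C2^{-j}$. So $\Theta_j\to\frac12(\hw+\omega)$ weakly, and by upper
semicontinuity
\begin{equation}\label{eq:final2}
 \limsup_{j\to\infty}\nu(\Theta_j,x)\leq\frac12\nu(\hw,x)
 \quad\text{for all }x\in B_2.
\end{equation}
Together \eqref{eq:final1} and \eqref{eq:final2} give $\nu(\hw,x)=0$.
Using \eqref{eq:final2} once more, we get $\nu(\Theta_j,x)<(pA)^{-1}$
for large $j$. Hence $\hw$ is a smooth K\"ahler form near every point
of $B_2$. This holds on almost every plaque of each flow box. After
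changing $\hw$ on a null set, it therefore holds on almost every leaf.

If $S\in[\omega]$ is another solution, then the constant sequence $S$
is an approximating sequence, and so $S=\hw$ almost everywhere by
Proposition~\ref{prop:stab}. Finally, suppose that $F_k\to F$
uniformly, with each $F_k$ satisfying \eqref{eq:norm}. The solutions
for the $F_k$ form an approximating sequence, and they converge to
$\hw$ in $L^1$ by Proposition~\ref{prop:closed}.
\end{proof}

\section{Ricci-flat metrics}\label{sec:RF}
We have no integrability for the derivatives of $\hw$, so we cannot
integrate the Bochner formula of $\hw$ over $X$. We use the metrics
$\omega_\e$ instead.

\begin{proof}[Proof of Corollary~\ref{cor:RF}]
Add a constant to $F$ so that \eqref{eq:norm} holds, and let $\hw$ be
given by Theorem~\ref{thm:main}. On almost every leaf
$\Ric(\hw)=\Ric(\omega)-\ddbar F=0$. Equation \eqref{eq:ric} now reads
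$\Ric(\omega_\e)=\e(\omega-\omega_\e)$, and so
\begin{equation}\label{eq:ricL1}
 \int_X|\Ric(\omega_\e)|_{\omega_\e}\,\omega_\e^n
 \leq C\e\int_X(1+\tr_{\omega_\e}\omega)\,\omega_\e^n=C\e(1+n).
\end{equation}

Let $s$ be a continuous, leafwise holomorphic tensor field. By the
Cauchy estimates its leafwise derivatives are continuous. Taking norms
and covariant derivatives with respect to $\omega_\e$, the Bochner
formula gives
\[ \Delta_\e|s|^2\geq|\nabla s|^2-C|\Ric(\omega_\e)||s|^2. \]
Since $|\partial|s|^2|\leq|s||\nabla s|$, it follows that
\[ \Delta_\e\log(1+|s|^2)\geq\frac{|\nabla s|^2}{(1+|s|^2)^2}
 -C|\Ric(\omega_\e)|. \]
Set $f_\e=(1+|s|^2_{\omega_\e})^{-1}$. Integrating the last inequality
and using \eqref{eq:ricL1}, we get
$\int_X|\nabla f_\e|^2_{\omega_\e}\omega_\e^n\leq C\e$. Therefore
\[ \int_X|\nabla f_\e|_\omega\,dm\leq
 \left(\int_X|\nabla f_\e|^2_{\omega_\e}\,dm\right)^{1/2}
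 \left(\int_X\tr_\omega\omega_\e\,dm\right)^{1/2}\to0. \]
The functions $f_\e$ converge in measure to $(1+|s|^2_{\hw})^{-1}$, so
Lemma~\ref{lem:erg} shows that $|s|_{\hw}$ is constant almost
everywhere. On almost every leaf the Bochner formula for the
Ricci-flat metric $\hw$ then gives
$|\nabla s|^2_{\hw}=\Delta_{\hw}|s|^2_{\hw}=0$.
\end{proof}

\section{Unbounded solutions}\label{sec:ex}
The example exploits the fact that the K\"ahler class can be changed
slowly over a large region, with almost no effect on the volume form.

\begin{proof}[Proof of Proposition~\ref{prop:example}]
Let $X$ be the inverse limit of the tori
$\mathbf{C}^n/k!\,\mathbf{Z}^{2n}$. This is a compact abelian group,
laminated by the cosets of a dense copy of $\mathbf{C}^n$. We use the
Euclidean form $\omega$ and the Haar measure, which is ergodic, and we
identify $(1,1)$-forms with Hermitian matrices. Smooth functions on
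$\mathbf{C}^n$ which are periodic under a finite index subgroup of
$\mathbf{Z}^{2n}$ form a dense subspace of $C^\infty(X)$.

Let $\mathcal N\subset C^\infty(X)$ be the closed subset defined by
\eqref{eq:norm}. For an integer $N\geq1$, let $\mathcal U_N$ consist
of those $F\in\mathcal N$ for which $\tr_\omega\hw>N$ on a set of
positive measure. This set is open, by the continuity statement in
Theorem~\ref{thm:main}. By Baire's theorem it is enough to show that
every periodic $F\in\mathcal N$ lies in the closure of $\mathcal U_N$.

Suppose that $F$ is periodic under $\ell\mathbf{Z}^{2n}$. For each
positive Hermitian matrix $P$ with $\det P=1$, Yau's theorem gives a
unique $\ell\mathbf{Z}^{2n}$-periodic function $h(\cdot,P)$ of mean
zero such that
\[ P+h_{i\bar j}(z,P)>0,\qquad
 \det\big(P+h_{i\bar j}(z,P)\big)=e^{F(z)}. \]
By the implicit function theorem $h$ is smooth in $(z,P)$.

Choose a smooth function $b:\mathbf{R}\to[1,N]$ with $b(t)=1$ for
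$t\geq-1$ and $b(t)=N$ for $t\leq-2$. For small $\delta>0$ define, on
the unit cube centered at the origin,
\[ \begin{gathered}
 P(z)=\operatorname{diag}\big(b(\delta\log|z|),\,b(\delta\log|z|)^{-1},1,\ldots,1\big),\\
 q(z)=\sum_i\big(P_{i\bar i}(z)-1\big)|z_i|^2.
\end{gathered} \]
The matrix $P(z)$ is constant near the origin, and equals the identity
$I$ near the boundary of the cube. So $P$ and $q$ extend smoothly and
$\mathbf{Z}^{2n}$-periodically. On the cube we have
$|z||DP|+|z|^2|D^2P|\leq C\delta$, and hence
$I+q_{i\bar j}=P+O(\delta)$.

For a large multiple $L$ of $\ell$, consider the periodic function
\[ U(z)=L^2q(z/L)+h\big(z,P(z/L)\big). \]
It satisfies
\[ I+U_{i\bar j}(z)=P(z/L)+h_{i\bar j}\big(z,P(z/L)\big)+\mathcal E(z),
 \qquad \|\mathcal E\|_{C^k}\leq C\delta+C_{k,\delta}L^{-1}, \]
where $h$ is differentiated in its first variable only. The sum of the
first two terms on the right is uniformly positive definite, and has
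determinant $e^F$. Taking first $\delta$ small and then $L$ large, we
find that $\omega+\ddbar U$ is K\"ahler, and that
$F'=\log\det(I+U_{i\bar j})$ is as close as we wish to $F$ in any
given $C^k$-norm.

By \eqref{eq:stokes} we have $F'\in\mathcal N$, and by uniqueness the
corresponding solution is $\omega+\ddbar U$. For large $L$ the matrix
$P(z/L)$ is constant on a period cell of $F$ around the origin. The
average of $I+U_{i\bar j}$ over this cell is
$\operatorname{diag}(N,N^{-1},1,\ldots,1)$. So its trace exceeds $N$
on a non-empty open periodic set, and $F'\in\mathcal U_N$.
\end{proof}

\end{document}
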